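\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bc}{\mathbf c}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bR}{\mathbf R}
\newcommand{\eps}{\varepsilon}
\newcommand{\inv}{^{-1}}
\newcommand{\cp}[1]{\langle #1\rangle}

\begin{document}
\title[Real components in $G/P$]
{Closure relations for all real components of Lusztig's strata in $G/P$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A totally nonnegative cell of a partial flag variety $G/P$ is one connected
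component of a real stratum defined by Lusztig. We determine the closure
relations among all components of all these strata, in terms of chains in the
Bruhat order decorated with signs. The description holds for every real
semisimple group, split or not, and for split symmetrizable Kac--Moody groups.
Rietsch's closure relations are the case in which every sign is positive. For
split groups we also find exactly which components have a regular CW complex as
their closure.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a semisimple group split over $\R$. Two opposite Bruhat
decompositions cut the real flag variety $G/B$ into strata $\cR_{v,w}$, one for
each pair $v\le w$ in the Weyl group. Lusztig \cite{Lus98} introduced
corresponding strata in every $G/P$. Exactly one connected component of each
stratum lies in the totally nonnegative part $(G/P)_{\ge0}$ of
\cite{Lus94,Lus98}, and that component is a cell \cite{Rie99}.

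Rietsch \cite{Rie06} determined the closure relations among these cells.
Williams \cite{Wil} showed that the resulting poset is shellable, and Galashin,
Karp and Lam \cite{GKL} proved that the cells form a regular CW complex. Bao and
He \cite{BH24} extended both the closure relations and the regularity theorem to
Kac--Moody groups. He and Xie \cite{HX1,HX2} have since treated twisted flag
varieties and the wonderful compactification. Each of these theorems concerns
one distinguished component in each stratum.

The other components have mostly been studied one stratum at a time. They were
counted for the open stratum of $G/B$ in \cite{Rie97,SSV} and for double Bruhat
cells in \cite{Zel}. They need not be cells: Alves and Saldanha \cite{AS} found
one in $SL_6/B$ with the homotopy type of a circle. We know of no earlier
general description of how the components of different strata are attached to
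one another.

We give such a description here. Take a saturated chain from $v$ to $w$ in the
Bruhat order and put a sign on each step. Inside any interval of length two the
chain can be moved to the other side, and the roots labelling the four steps
prescribe the new signs. We prove that the components of $\cR_{v,w}$ are the
classes of signed chains under this move, and that \emph{the closure of a
component is the union of the components given by the segments of its chains}
(Theorem~\ref{t:B}). Theorem~\ref{t:P} is the corresponding statement for $G/P$.
The chains with only plus signs give the closure relations of \cite{Rie06}. Both
theorems hold for Kac--Moody groups. They also hold for non-split real groups,
where one simply forgets the signs on roots of multiplicity greater than one.

We then determine how far the regularity theorem extends. For split $G$, the
closure of a component is a regular CW complex, with components as its cells, if
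and only if it contains at most one component of each stratum. This happens if
and only if the class has only one choice of signs on a given chain
(Theorem~\ref{t:thin}). In the open stratum of $G/P$ these components are
precisely the totally positive parts for the various pinnings. Thus Rietsch's
closure relations characterize total positivity.

Our proof uses the product charts of Kazhdan and Lusztig \cite{KL,KWY}. Bao and
He \cite{BH24} use them to study components which lie entirely inside all the
relevant charts, a condition that can fail already for $SL_3$. We use them to
multiply arbitrary components, much as one glues flow lines in Morse theory
\cite{CJS}. The main difficulty is to show that all relations for this
multiplication come from intervals of length at most two. We reduce this to a
statement about the ends of a stratum, Lemma~\ref{l:ends}, which is proved with
Deodhar's recursion \cite{Deo}.

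In the last section we need certain involutions of closed Richardson varieties.
They are analogous to the cluster torus actions whose extension to
compactifications is studied in \cite{GKS,BGS}. We construct them directly.
Intervals of length two are also used in \cite{BGL}, in a different way, to
study the $d$-invariant that appears in Proposition~\ref{p:thin}.

\section{Preliminaries}

\subsection{}
The group $G$ may be of either of two kinds. We refer to \cite{BT} and
\cite{Kum}, respectively, for their structure.
\begin{itemize}
\item[(a)] $G$ is the group of real points of a connected, simply connected
semisimple algebraic group over $\R$. Then $T$ is a maximal split torus, $B^\pm$
are opposite minimal parabolic subgroups containing $T$, $W$ is the relative
Weyl group, and $\Phi$ is the set of relative roots $\beta$ such that $2\beta$
is not a root.
\item[(b)] $G$ is a simply connected split minimal Kac--Moody group over $\R$,
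with symmetrizable Cartan matrix and linearly independent simple roots. Then
$T$, $B^\pm$ and $W$ are as usual, and $\Phi$ is the set of real roots.
\end{itemize}
Let $U^\pm$ be the unipotent radical of $B^\pm$, and let $\alpha_i$ and $s_i$,
for $i\in I$, be the simple roots and reflections. For $\beta\in\Phi$ let
$U_\beta$ be the root group; in case (a) its Lie algebra is
$\mathfrak g_\beta\oplus\mathfrak g_{\beta/2}$. Put $m_\beta=\dim U_\beta$. This
multiplicity is $W$-invariant, and it equals $1$ when $G$ is split.

For $J\subseteq I$ let $P_J\supseteq B^+$ and $W_J$ be the parabolic subgroups,
and let $W^J$ be the set of shortest representatives for $W/W_J$. We write
\[
\pi:\cB=G/B^+\longrightarrow \cP^J=G/P_J
\]
for the projection. All spaces carry the real topology. In case (b) this is the
direct limit topology, and each of our arguments takes place inside a
finite-dimensional Schubert variety. Let $e_u=\dot uB^+$ be the $T$-fixed point
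attached to $u\in W$.

\subsection{}\label{s:cells}
Put $\Omega_w=U^+e_w$, $\Omega^v=U^-e_v$ and $\cR_{v,w}=\Omega^v\cap\Omega_w$.
The stratum $\cR_{v,w}$ is nonempty exactly when $v\le w$, and it is a
semialgebraic manifold. The set
\[
Z_{v,w}=\overline{\Omega^v}\cap\overline{\Omega_w}
=\bigsqcup_{v\le a\le b\le w}\cR_{a,b}
\]
is compact. By a \emph{component} we mean a connected component of a stratum,
and $\cp z$ denotes the component containing $z$.

Fix a cocharacter $\gamma$ of $T$ that is positive on the simple roots. Then
$\gamma(t)$ contracts $\Omega_w$ to $e_w$ as $t\to0$, and $\Omega^v$ to $e_v$ as
$t\to\infty$, uniformly on compact sets. Hence every component of $\cR_{v,w}$
has $e_v$ and $e_w$ in its closure. In exponential coordinates $\Omega_w$ is a
vector space on which $\gamma$ has positive weights. So there is a sphere
$\Sigma_w\subset\Omega_w$ such that the action gives
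\begin{equation}\label{e:sphere}
\Omega_w\setminus\{e_w\}\cong\R_{>0}\times\Sigma_w.
\end{equation}

\subsection{}\label{s:charts}
The open set $\cO_u=\dot uU^-e_1$ contains $\Omega_u$ and $\Omega^u$, and a
$W$-conjugate of $\gamma$ contracts it to $e_u$. Let
$U_u^\pm=U^\pm\cap\dot uU^-\dot u\inv$. Every $z\in\cO_u$ has unique expressions
\[
z=g\,\phi_u(z)=h\,\psi_u(z),\qquad
g\in U_u^-,\quad \phi_u(z)\in\Omega_u,\quad h\in U^+_u,\quad \psi_u(z)\in\Omega^u,
\]
which depend algebraically on $z$. The map
$(\phi_u,\psi_u):\cO_u\to\Omega_u\times\Omega^u$ is a $T$-equivariant
isomorphism; see \cite{KL,KWY} and \cite[\S3.3]{BH24}. It sends $x\in\Omega_u$
to $(x,e_u)$ and $y\in\Omega^u$ to $(e_u,y)$. Since $\phi_u$ preserves
$U^-$-orbits and $\psi_u$ preserves $U^+$-orbits, it restricts to
\begin{equation}\label{e:chart}
\cR_{v,w}\cap\cO_u\cong\cR_{v,u}\times\cR_{u,w}.
\end{equation}
In particular, for $z\in\cR_{v,w}$ the set $\{u\mid z\in\cO_u\}$ has least
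element $v$ and greatest element $w$.

\subsection{}\label{s:panels}
Let $s$ be a simple reflection, with root $\alpha$, and put $m=m_\alpha$ and
$W^s=\{u\mid us>u\}$. The projection $\cB\to G/P_s$ is a locally trivial bundle
of $m$-spheres, called \emph{$s$-panels}. Let $u\in W^s$. Then
$\Omega_u\cup\Omega_{us}$ is a union of panels, each with exactly one point in
$\Omega_u$, and $\Omega_{us}\cong\Omega_u\times\R^m$ compatibly with the panels.
Likewise $\Omega^u\cup\Omega^{us}$ is a union of panels, each with exactly one
point in $\Omega^{us}$. For $z\in\Omega^u$ let $z^s$ be the point of
$\Omega^{us}$ on the panel of $z$. It depends continuously on $z\in\Omega^u$.

For $v\le w$ in $W^s$ we obtain homeomorphisms
\begin{gather}
\cR_{v,w}\cong\cR_{vs,ws},\qquad z\mapsto z^s,\label{e:shift}\\
\cR_{v,ws}\sqcup\cR_{vs,ws}\cong\cY\times\R^m,\qquad
\cY=\cR_{v,w}\sqcup\cR_{vs,w}\subseteq\Omega_w.\label{e:bundle}
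\end{gather}
In \eqref{e:bundle} the subset $\cR_{vs,ws}$ is closed, and it is the graph of a
continuous map $\cR_{v,w}\to\R^m$. This is the recursion of \cite{Deo}. By the
lifting property of the Bruhat order, every pair $a<b$ has the form $(vs,ws)$ or
$(v,ws)$ for some $s$ and some $v\le w$ in $W^s$.

\subsection{}\label{s:bruhat}
We use the following properties of the Bruhat order \cite[Chapter~2]{BB}. An
interval of length two has exactly two middle elements. Any two maximal chains
of an interval can be joined by changing one element at a time; this follows
from shellability. If $v\le w$ lie in $W^s$, then some maximal chain of $[v,w]$
lies in $W^s$.

The \emph{root} of a cover $u\lessdot u'$ is the positive $\beta\in\Phi$ with
$u'=s_\beta u$. Let $k(u)$ be the number of letters $s_i$ with $m_{\alpha_i}=1$
in a reduced word for $u$. Braid moves do not change this number. A cover
deletes one letter, whose simple root is conjugate to the root of the cover.
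Hence each maximal chain of $[v,w]$ has exactly $k(w)-k(v)$ steps whose root has
multiplicity one.

\begin{lem}\label{l:short}
If $v\le w$ and $\ell(w)-\ell(v)\le2$, then $\cR_{v,w}$ has $2^{k(w)-k(v)}$
components.
\end{lem}

\begin{proof}
We use induction on the length of the upper element. By \eqref{e:shift} it is
enough to treat $\cR_{v,ws}$ for $v\le w$ in $W^s$ with $\ell(w)-\ell(v)\le1$.
Here $vs\not\le w$, since $vs\ne w$. So \eqref{e:bundle} gives
$\cR_{v,ws}\cong\cR_{v,w}\times(\R^m\setminus\{0\})$.
\end{proof}

\section{Total positivity and signed chains}

\subsection{}\label{s:pos}
Suppose that $G$ is split and fix a pinning, with root homomorphisms
$y_i:\R\to U_{-\alpha_i}$. The totally nonnegative part $\cB_{\ge0}$ is the
closure of the set of points $y_{i_1}(t_1)\cdots y_{i_n}(t_n)e_1$ with all
$t_j>0$. Put $\cR^{>0}_{v,w}=\cR_{v,w}\cap\cB_{\ge0}$. We need two facts.
\begin{itemize}
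\item[(P1)] $\cR^{>0}_{v,w}$ is a cell of dimension $\ell(w)-\ell(v)$ and a
component of $\cR_{v,w}$; see \cite{Rie99} and \cite[Theorem~B]{BH24}.
\item[(P2)] The map \eqref{e:shift} takes $\cR^{>0}_{v,w}$ onto
$\cR^{>0}_{vs,ws}$. This is read off from the parametrizations of these cells in
\cite[Theorem~11.3]{MR} and \cite{BH21}, which differ by a last factor $\dot s$.
\end{itemize}
For a cover $u\lessdot u'$ with root $\beta$ we have $\cR_{u,u'}\cong\R^*$, with
$T$ acting through $\beta$. We write $\cR^+_{u,u'}$ for the component
$\cR^{>0}_{u,u'}$ and $\cR^-_{u,u'}$ for the other one.

\subsection{}
A non-split $G$ contains a split semisimple subgroup $G_0$ with maximal torus
$T$ and root system $\Phi$ \cite[Th\'eor\`eme~7.2]{BT}. Fix $G_0$ and a pinning
of it. Its flag variety $\cB_0$ embeds in $\cB$, compatibly with the strata and
with the maps $\phi_u$, $\psi_u$ and $z\mapsto z^s$. We let $\cR^\pm_{u,u'}$ be
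the component of $\cR_{u,u'}$ that contains the component of the same name in
$\cB_0$. If the root of the cover has multiplicity greater than one, then
$\cR^+_{u,u'}=\cR^-_{u,u'}$ by Lemma~\ref{l:short}.

\subsection{}
Let $C$ be a component of $\cR_{v,u}$ and $D$ a component of $\cR_{u,w}$. By
\eqref{e:chart}, $C\times D$ is a connected subset of $\cR_{v,w}$. Define
$C*D$ to be the component containing it. Thus
\[
\cp z=\cp{\phi_u(z)}*\cp{\psi_u(z)}\qquad\text{for }z\in\cO_u,
\]
and the factorizations of a component at $u$ correspond to the connected
components of its intersection with $\cO_u$. As $e_u$ lies in the closure of
both $C$ and $D$, we have
\begin{equation}\label{e:factors}
C\cup D\subseteq\overline{C*D}.
\end{equation}

\begin{lem}\label{l:diamond}
Let $v\lessdot u\lessdot w$ and $v\lessdot u'\lessdot w$ be the two maximal
chains of an interval of length two, with roots $\beta_1,\beta_2$ and
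$\beta_1',\beta_2'$ respectively. These two pairs are bases of the same lattice
$L$. For every homomorphism $\chi:L\to\{\pm1\}$,
\[
\cR_{v,u}^{\chi(\beta_1)}*\cR_{u,w}^{\chi(\beta_2)}
=\cR_{v,u'}^{\chi(\beta_1')}*\cR_{u',w}^{\chi(\beta_2')}.
\]
\end{lem}

\begin{proof}
Passing to $\cB_0$, we may assume that $G$ is split. The roots in each pair are
distinct because $v\ne w$, so they are linearly independent. The
complexification of $\cR_{v,w}$ is an irreducible surface. By \eqref{e:chart} it
contains two dense open copies of $(\C^*)^2$, on which $T(\C)$ acts through
$(\beta_1,\beta_2)$ and $(\beta'_1,\beta'_2)$. The kernel of the action is
therefore the annihilator of each of the two lattices, and so the lattices are
equal.

By (P1), $\cR^{>0}_{v,w}$ is a Zariski dense component. It meets $\cO_u$, so it
is a product $\cR_{v,u}^{\eps_1}*\cR_{u,w}^{\eps_2}$. Both signs are $+$, by
\eqref{e:factors} and because $\cB_{\ge0}$ is closed. The same holds for $u'$,
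which proves the case $\chi=1$.

For general $\chi$ choose $t\in T(\C)$ with $\mu(t)=\chi(\mu)$ for all
$\mu\in L$. It acts on both tori by changing signs of coordinates. Hence its
action on the surface commutes with complex conjugation and permutes the
components of $\cR_{v,w}$. Apply $t$ to the identity for $\chi=1$.
\end{proof}

\begin{defn}
A \emph{signed chain} $\bc$ from $v$ to $w$ is a chain
$v=u_0\lessdot\dots\lessdot u_d=w$, with $d\ge0$, together with a sign $\eps_i$
on each cover $u_{i-1}\lessdot u_i$. A \emph{segment} of $\bc$ is its
restriction to $u_i\lessdot\dots\lessdot u_j$ for some $i\le j$. Two signed
chains are \emph{equivalent} if they are joined by a sequence of the following
moves.
\begin{itemize}
\item[(M1)] Take two consecutive covers, with roots $\beta_1,\beta_2$ and signs
$\delta_1,\delta_2$. Replace the element between them by the other middle
element of the interval. Give a new cover with root $a\beta_1+b\beta_2$ the sign
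$\delta_1^a\delta_2^b$.
\item[(M2)] Reverse the sign on a cover whose root has multiplicity greater than
one.
\end{itemize}
\end{defn}

The move (M2) does not occur for split groups. To a signed chain from $v$ to $w$
we attach the component
\[
\cR(\bc)=\cR^{\eps_1}_{u_0,u_1}*\dots*\cR^{\eps_d}_{u_{d-1},u_d}
\]
of $\cR_{v,w}$, which is $\{e_v\}$ if $d=0$. Lemma~\ref{l:local} will show that
no brackets are needed.

\section{Closure relations for the components in $\cB$}

Our result for the full flag variety is the following.

\begin{thm}\label{t:B}
Let $v\le w$.
\begin{enumerate}
\item The map $\bc\mapsto\cR(\bc)$ induces a bijection from the equivalence
classes of signed chains from $v$ to $w$ onto the components of $\cR_{v,w}$.
\item The closure of $\cR(\bc)$ is the union of the $\cR(\bc')$, where $\bc'$
runs over the segments of the signed chains equivalent to $\bc$.
\end{enumerate}
\end{thm}

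We first compare two charts near a boundary point.

\begin{lem}\label{l:local}
Let $v\le u\le u'\le w$ and $y\in\cR_{u,w}\cap\cO_{u'}$. Put
$D=\cp{\phi_{u'}(y)}$ and $E=\cp{\psi_{u'}(y)}$. Every $z\in\cR_{v,w}$
sufficiently close to $y$ lies in $\cO_u\cap\cO_{u'}$ and satisfies
\[
\cp{\psi_u(z)}=D*E,\qquad \cp{\psi_{u'}(z)}=E,\qquad
\cp{\phi_{u'}(z)}=\cp{\phi_u(z)}*D.
\]
Consequently the product $*$ is associative.
\end{lem}

\begin{proof}
The first two equalities hold by continuity, since $\psi_u(y)=y$ and components
are open in their strata. For $x\in\cO_{u'}$ define a path $x_t$,
$1\le t\le\infty$, by
\[
\phi_{u'}(x_t)=\phi_{u'}(x),\qquad \psi_{u'}(x_t)=\gamma(t)\psi_{u'}(x).
\]
It runs from $x$ to $\phi_{u'}(x)$ inside the $U^-$-orbit of $x$. The path $y_t$
lies in $\Omega^u\subseteq\cO_u$. By compactness the path $z_t$ lies in
$\Omega^v\cap\cO_u$ when $z$ is close to $y$. Applying $\phi_u$ gives a path in
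$\cR_{v,u}$, so $\cp{\phi_u(z_\infty)}=\cp{\phi_u(z)}$. The point
$\psi_u(z_\infty)\in\cR_{u,u'}$ is close to $y_\infty$, so it lies in $D$. This
proves the third equality.

Now let $C,D,E$ be any components of $\cR_{v,u}$, $\cR_{u,u'}$ and $\cR_{u',w}$.
Choose $y$ as above. Since $e_u\in\overline C$, there are points $z$ arbitrarily
close to $y$ with $\phi_u(z)\in C$ and $\psi_u(z)=y$. For these,
$C*(D*E)=\cp z=(C*D)*E$.
\end{proof}

\begin{lem}\label{l:closure}
For components $C$ and $C'$ the following are equivalent: $C'$ meets
$\overline C$; $C'$ is contained in $\overline C$; $C=D*C'*E$ for some
components $D$ and $E$.
\end{lem}

\begin{proof}
The third condition implies the second by \eqref{e:factors}, and the second
implies the first. Suppose that $z_n\in C$ converges to
$x\in C'\subseteq\cR_{v',w'}$. For large $n$ the points $z_n'=\phi_{w'}(z_n)$
and $z''_n=\psi_{v'}(z_n')$ are defined, and both sequences converge to $x$.
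Since $z_n''\in\cR_{v',w'}$, eventually $z''_n\in C'$. Then
$C=\cp{\phi_{v'}(z_n')}*C'*\cp{\psi_{w'}(z_n)}$.
\end{proof}

For a component $C$ of $\cR_{v,w}$, with $v,w\in W^s$, let $C^s$ be its image
under \eqref{e:shift}. For a signed chain $\bc$ contained in $W^s$, let $\bc s$
be obtained by multiplying each element by $s$ on the right and keeping the
signs.

\begin{lem}\label{l:shift}
If $\bc$ is contained in $W^s$, then $\cR(\bc)^s=\cR(\bc s)$.
\end{lem}

\begin{proof}
For a single cover this follows from (P2). It remains to show
$(C*D)^s=C^s*D^s$ for components $C$ of $\cR_{v,u}$ and $D$ of $\cR_{u,w}$,
where $v,u,w\in W^s$.

Choose $x\in C$ and $y_n\in D$ with $y_n\to e_u$. Let $z_n\in C*D$ be the point
with $\phi_u(z_n)=x$ and $\psi_u(z_n)=y_n$. Then $z_n\to x$, and $z_n=h_ny_n$
where $h_n$ converges to some $h$ in $U_u^+$. Since
$z_n^s\to x^s\in\cR_{vs,us}$, for large $n$ we have $z_n^s\in\cO_{us}$ and
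$\phi_{us}(z_n^s)\in C^s$.

The points $z_n^s$ and $h_ny_n^s$ lie on the panel of $z_n$. Their limits $x^s$
and $he_{us}$ lie on the panel of $x$ and differ from $x$. Join the limits by a
path in this panel that avoids $x$. Such a path lies in
$\Omega_{us}\subseteq\cO_{us}$. By local triviality, for large $n$ there is a
nearby path from $z_n^s$ to $h_ny_n^s$ in the panel of $z_n$. It avoids $z_n$,
so it lies in $\Omega_{ws}\cap\cO_{us}$, and $\psi_{us}$ maps it into
$\cR_{us,ws}$. Finally $\psi_{us}(h_ny_n^s)=y_n^s$, because
$U_u^+\subseteq U_{us}^+$. Hence $\psi_{us}(z_n^s)\in D^s$.
\end{proof}

\begin{lem}\label{l:onto}
Equivalent signed chains give the same component. Given a component $C$ of
$\cR_{v,w}$ and any maximal chain of $[v,w]$, some choice of signs on that chain
gives $C$.
\end{lem}

\begin{proof}
The first statement follows from Lemmas~\ref{l:short} and \ref{l:diamond} and
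associativity. By Section~\ref{s:bruhat} it then suffices to represent $C$ by
one signed chain. We use induction on the length of the upper element, in the
notation of Section~\ref{s:panels}.

A component of $\cR_{vs,ws}$ has the form $C_0^s$. Represent $C_0$ by a chain in
$W^s$ and apply Lemma~\ref{l:shift}.

Let $C$ be a component of $\cR_{v,ws}$, and take a panel that meets $C$. Its
intersection with $\cR_{v,ws}$ is a sphere with one or two points removed, and
one of these points lies in $\Omega_w$. That point belongs to $\overline C$.
Hence $C$ meets $\cO_w$, and $C=C_0*D$ for components $C_0$ of $\cR_{v,w}$ and
$D$ of $\cR_{w,ws}$. The induction hypothesis applies to $C_0$. Also $D$ is one
of $\cR^\pm_{w,ws}$, since $\cR_{w,ws}$ is connected if $m>1$ and is unchanged
on passing to $\cB_0$ if $m=1$.
\end{proof}

The next lemma explains why longer intervals contribute no new relations.
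Cohomology is taken with coefficients in $\mathbb F_2$.

\begin{lem}\label{l:ends}
If $a\le b$ and $\ell(b)-\ell(a)\ge3$, then $H^2_c(\cR_{a,b})=0$.
\end{lem}

\begin{proof}
By repeated use of \eqref{e:shift} we may assume $(a,b)=(v,ws)$, with $v\le w$
in $W^s$ and $\ell(w)-\ell(v)\ge2$. From \eqref{e:shift} and \eqref{e:bundle} we
get an exact sequence
\[
H^1_c(\cR_{v,w})\longrightarrow H^2_c(\cR_{v,ws})\longrightarrow H_c^{2-m}(\cY).
\]
Let $S$ be either $\cR_{v,w}$ or $\cY$. It is enough to show that
$H^0_c(S)=H^1_c(S)=0$. By \eqref{e:sphere} we have
$S\cong\R\times(S\cap\Sigma_w)$. So we must show that $S\cap\Sigma_w$ has no
compact connected component, or equivalently that no connected component of $S$
is closed in $\Omega_w\setminus\{e_w\}$.

Each connected component of $S$ contains a component $C$ of $\cR_{v,w}$, because
a component $D$ of $\cR_{vs,w}$ lies in the closure of $\cR^+_{v,vs}*D$. The
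interval $[v,w]$ has at least two atoms, so it has an atom $u\ne vs$, and
$u\ne w$. By Lemmas~\ref{l:onto} and \ref{l:closure}, $\overline C$ meets
$\cR_{u,w}$. This stratum lies in $\Omega_w\setminus\{e_w\}$ and is disjoint
from $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:B}]
Part (2) follows from part (1) and Lemma~\ref{l:closure}. The map in (1) is well
defined and surjective by Lemma~\ref{l:onto}. We prove injectivity by induction
on $d=\ell(w)-\ell(v)$. By Section~\ref{s:bruhat} there are at most
$2^{k(w)-k(v)}$ equivalence classes, so Lemma~\ref{l:short} settles $d\le2$.

Let $d\ge3$, and let $\mathcal S$ be the set of classes of signed chains from
$v$ to $w$. For $v<u<w$ define
\[
F_u:\cR_{v,w}\cap\cO_u\longrightarrow\mathcal S
\]
by concatenating signed chains that represent $\cp{\phi_u(z)}$ and
$\cp{\psi_u(z)}$. By induction $F_u$ is well defined. It is locally constant,
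hence invariant under $\gamma(\R_{>0})$. Put
\[
L=Z_{v,w}\cap\Sigma_w,\qquad M=\cR_{v,w}\cap\Sigma_w,\qquad
\partial=L\setminus M=\bigsqcup_{v<u<w}\cR_{u,w}\cap\Sigma_w.
\]
The sets $L$ and $\partial$ are compact. If $y\in\partial$ lies in $\cR_{u,w}$
and in $\cO_{u'}$, with $u'\ne w$, then $u\le u'<w$. Lemma~\ref{l:local} and the
induction hypothesis show that $F_u=F_{u'}$ at all points of $\cR_{v,w}$ near
$y$. Thus all the functions $F_{u'}$ with $y\in\cO_{u'}$ agree near $y$.

We glue these functions near $\partial$. Choose compact sets
$K_u\subseteq L\cap\cO_u$, for $v<u<w$, whose interiors in $L$ cover $\partial$.
Let $Q$ be the set of $z\in M$ for which there are $u,u'$ with
$z\in K_u\cap K_{u'}$ and $F_u(z)\ne F_{u'}(z)$. By the last paragraph,
$\overline Q$ misses $\partial$. So
$N=\bigcup_u\operatorname{int}K_u\setminus\overline Q$ is an open neighbourhood
of $\partial$ in $L$. The restrictions of the $F_u$ to the sets
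$\operatorname{int}K_u$ define a locally constant function $F$ on $N\cap M$.
Near any $y\in\partial\cap\cO_u$ it agrees with $F_u$.

The set $M\setminus N$ is compact. By \eqref{e:sphere} and Lemma~\ref{l:ends},
$H^1_c(M)=H^2_c(\cR_{v,w})=0$. Consider the exact sequence
\[
H^0(M)\longrightarrow\varinjlim_{K\text{ compact}}H^0(M\setminus K)
\longrightarrow H^1_c(M),
\]
and apply it to the indicator functions of the fibres of $F$. It shows that,
after shrinking $N$, the function $F$ is constant on $C\cap N$ for each
component $C$ of $\cR_{v,w}$.

Finally let $\cR(\bc)=C$. Cut $\bc$ at an interior element $u$, and let $D$ and
$E$ be the components given by its lower and upper parts. Take
$y\in E\cap\Sigma_w$. There are points $z\in C$ arbitrarily close to $y$ with
$\phi_u(z)\in D$ and $\psi_u(z)\in E$. Moving them slightly by $\gamma$, we may
take them in $\Sigma_w$. At these points $F(z)=F_u(z)$ is the class of $\bc$.
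This class is therefore determined by $C$.
\end{proof}

\begin{ex}\label{ex:SL3}
Let $G=SL_3(\R)$ and $\theta=\alpha_1+\alpha_2$. Four moves take us around the
maximal chains of $[1,w_0]$:
\[
\begin{array}{lll}
\text{chain}&\text{roots}&\text{signs}\\ \hline
1,\ s_1,\ s_1s_2,\ w_0&\alpha_1,\theta,\alpha_2&(a,\ b,\ c)\\
1,\ s_2,\ s_1s_2,\ w_0&\alpha_2,\alpha_1,\alpha_2&(ab,\ a,\ c)\\
1,\ s_2,\ s_2s_1,\ w_0&\alpha_2,\theta,\alpha_1&(ab,\ ac,\ a)\\
1,\ s_1,\ s_2s_1,\ w_0&\alpha_1,\alpha_2,\alpha_1&(bc,\ ab,\ a)\\
1,\ s_1,\ s_1s_2,\ w_0&\alpha_1,\theta,\alpha_2&(bc,\ b,\ ab).
\end{array}
\]
The four sign vectors with $b=ac$ return to themselves, and the other four are
exchanged in pairs. This gives the six components of $\cR_{1,w_0}$. The closure
of each of the first four contains $4$, $8$ and $6$ components of dimensions
$2$, $1$ and $0$. For each of the other two the numbers are $8$, $14$ and $6$.
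\end{ex}

\section{The strata of $\cP^J$ and the fibres over them}\label{s:strata}

For $w\in W^J$ the map $\pi$ takes $\Omega_w$ homeomorphically onto a Schubert
cell of $\cP^J$. Hence the sets
\[
\cP_{v,w}=\pi(\cR_{v,w})\cong\cR_{v,w},\qquad w\in W^J,\quad v\le w,
\]
partition $\cP^J$. These are Lusztig's strata. The stratum written
$\cP^J_{x,u,w}$ in \cite{Rie06} is our $\cP_{xu\inv,w}$.

Call $r\in W_J$ \emph{admissible} for $v$ if $\ell(vr)=\ell(v)+\ell(r)$. Let
$w\in W^J$, let $v\le w$, and let $r$ be admissible for $v$. Composing the maps
\eqref{e:shift} along a reduced word for $r$ gives a homeomorphism
\[
\cR_{v,w}\cong\cR_{vr,wr},\qquad z\mapsto z^r,\qquad\text{with }\pi(z^r)=\pi(z).
\]
If $z=ge_1$ with $g\in U^-\dot v$, then $z^r=ge_r$, so the word does not matter.

The same operation can be carried out on a signed chain $\bc$ from $v$ to $w$.
For each letter $s$ of the word in turn, pass to an equivalent chain contained
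in $W^s$ and multiply it by $s$. Call the result $\bc^r$. Lemma~\ref{l:shift}
gives $\cR(\bc^r)=\cR(\bc)^r$. By Theorem~\ref{t:B}, the class of $\bc^r$
depends only on $r$ and the class of $\bc$.

\begin{lem}\label{l:fibre}
Let $z\in\cR_{v,w}$ with $w\in W^J$, and let $X\subseteq\cB$ be a union of
components. If $X\cap\pi\inv(\pi(z))$ is compact and nonempty, then it contains
$z^r$ for some $r$ admissible for $v$.
\end{lem}

\begin{proof}
Write $z=ge_1$ with $g\in U^-\dot v$; then also $g\in B^+\dot wB^+$. The fibre
through $z$ is $gF$, where $F=\bigcup_{r\in W_J}\Omega_r$. Put
$K=g\inv X\cap F$.

Let $H$ be the identity component of $T$, or a root group $U_\beta$ with
$\beta>0$ and $v\beta<0$. For $x\in F$, the set $gHx$ lies in a single
$U^-$-orbit, because $\dot vH\dot v\inv\subseteq B^-$. It also lies in a single
$U^+$-orbit, because $H\subseteq B^+$ and $g\Omega_r\subseteq\Omega_{wr}$ for
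$r\in W_J$. Being connected, it lies in a single component. So $K$ is stable
under each such $H$.

Taking a limit under $\gamma$, we see that $K$ contains a point $e_r$ with
$r\in W_J$. Choose $r$ of minimal length. If $r$ were not admissible, there
would be a root $\beta>0$ with $v\beta<0$ and $r\inv\beta<0$. Then
$\overline{U_\beta e_r}\subseteq K$ would contain $e_{s_\beta r}$, and
$s_\beta r<r$. Hence $r$ is admissible, and $z^r=ge_r\in X$.
\end{proof}

In particular, suppose that $\pi$ is injective on a stratum $\cR_{a,b}$. The
lemma applies to $X=\cR_{a,b}$ and shows that $(a,b)=(vr,wr)$ with $v,w,r$ as
above. So $\pi$ maps $\cR_{a,b}$ homeomorphically onto a stratum of $\cP^J$.

\begin{defn}\label{d:order}
Let $\mathcal S^J$ be the set of equivalence classes of signed chains whose last
element lies in $W^J$. For $\bc,\bc'\in\mathcal S^J$, with $\bc'$ starting at
$v'$, write $\bc'\preceq\bc$ if there is an $r$ admissible for $v'$ such that
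$(\bc')^r$ is equivalent to a segment of a signed chain in the class $\bc$.
\end{defn}

\section{Components in $\cP^J$ and their closure relations}

For $\bc\in\mathcal S^J$ put $\cP(\bc)=\pi(\cR(\bc))$. We can now state the main
theorem.

\begin{thm}\label{t:P}
The map $\bc\mapsto\cP(\bc)$ is a bijection from $\mathcal S^J$ onto the set of
connected components of the strata of $\cP^J$, and
\[
\overline{\cP(\bc)}=\bigsqcup_{\bc'\preceq\bc}\cP(\bc').
\]
\end{thm}

\begin{proof}
The bijection comes from Theorem~\ref{t:B}(1). Since $\overline{\cR(\bc)}$ is
compact, $\overline{\cP(\bc)}=\pi(\overline{\cR(\bc)})$. By
Theorem~\ref{t:B}(2), the relation $\bc'\preceq\bc$ says that
$\cR(\bc')^r\subseteq\overline{\cR(\bc)}$ for some admissible $r$. Applying
$\pi$ then gives $\cP(\bc')\subseteq\overline{\cP(\bc)}$.

Conversely, suppose that $z\in\cR(\bc')$ and $\pi(z)\in\overline{\cP(\bc)}$.
Lemma~\ref{l:fibre} applies to $X=\overline{\cR(\bc)}$ and gives an admissible
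$r$ with $z^r\in X$. Then $\cR(\bc')^r\subseteq X$ by Lemma~\ref{l:closure}.
\end{proof}

By Lemma~\ref{l:onto}, each class has a representative on every maximal chain of
its interval. So the strata met by a closure do not depend on the component.

\begin{cor}\label{c:shadow}
The closure of any component of $\cP_{v,w}$ meets $\cP_{v',w'}$ if and only if
$v\le v'r\le w'r\le w$ for some $r$ admissible for $v'$.\qed
\end{cor}

Let us recover the totally nonnegative case. Suppose that $G$ is split. A signed
chain representing $\cR^{>0}_{v,w}$ has only plus signs, by \eqref{e:factors}
and because $\cB_{\ge0}$ is closed. Such chains are preserved by (M1), by taking
segments, and by $\bc\mapsto\bc^r$. So Theorem~\ref{t:P} says that the closure
of $\cP^{>0}_{v,w}=\pi(\cR^{>0}_{v,w})$ is the union of the $\cP^{>0}_{v',w'}$
with $(v',w')$ as in Corollary~\ref{c:shadow}. This is
\cite[Theorem~6.1]{Rie06}, where our $r$ is called $u_1'$, together with its
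Kac--Moody version from \cite{BH24}.

\section{Components whose closure is a regular CW complex}

In this section $G$ is split, of either kind. The move (M1) is a bijection on
sign vectors. So the number of sign vectors that represent a component of
$\cR_{v,w}$ is the same on every maximal chain of $[v,w]$. We call the component
\emph{thin} if this number is one, borrowing the word from \cite{AS}. By
Theorem~\ref{t:B} and Lemma~\ref{l:onto},
\begin{equation}\label{e:thin}
C\text{ is thin}\iff
\overline C\text{ contains at most one component of each }\cR_{a,b}.
\end{equation}
Indeed, two components of $\cR_{a,b}$ in $\overline C$ give two sign vectors on
a chain through $a$ and $b$, while two sign vectors differ on some cover. In
particular thinness does not depend on the pinning. The cell $\cR^{>0}_{v,w}$ is
thin, and so is every factor of a thin component.

\begin{thm}\label{t:thin}
Let $w\in W^J$ and let $C$ be a component of $\cR_{v,w}$. The following are
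equivalent.
\begin{enumerate}
\item $C$ is thin.
\item $\overline{\pi(C)}$ contains at most one component of each stratum of
$\cP^J$.
\item The components contained in $\overline{\pi(C)}$ are the open cells of a
regular CW complex.
\item There is a homeomorphism $\overline{\cP^{>0}_{v,w}}\to\overline{\pi(C)}$
taking each totally nonnegative cell onto a component of the same stratum.
\end{enumerate}
If $J=\emptyset$, they are also equivalent to
\begin{enumerate}
\item[(5)] $\overline C$ is homeomorphic to a closed ball.
\end{enumerate}
\end{thm}

The proof uses the regularity theorem: $\overline{\cP^{>0}_{v,w}}$ is a regular
CW complex, and in particular a closed ball with interior $\cP^{>0}_{v,w}$
(\cite[Theorem~1.1]{GKL}, \cite[Theorem~D]{BH24}). We will transport it to the
thin components by algebraic involutions.

Let $\bZ_{v,w}$ be the complex Richardson variety with real points $Z_{v,w}$,
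and let $\bR_{v,w}$ be its open stratum. The variety $\bZ_{v,w}$ is projective,
irreducible and normal; see \cite{KS} for the Kac--Moody case. For a dominant
weight $\lambda$ let $L_\lambda$ be the usual line bundle. Let $p_{u,\lambda}$
be its section given by the coordinate of extremal weight $u\lambda$, which has
no zero on $\cO_u$. If $\lambda$ has stabilizer $W_J$, then $L_\lambda$ is
pulled back from a very ample bundle on the image of $\bZ_{v,w}$ under $\pi$.

A \emph{sign change} of $\bZ_{v,w}$ is an automorphism $\tau$, defined over
$\R$, which satisfies $\tau^2=1$, commutes with $T$, and fixes every $e_u$ in
$\bZ_{v,w}$. The strata are determined by limits under $\gamma$, so $\tau$
preserves each of them. It therefore fixes every divisor supported outside
$\bR_{v,w}$. Applying this to the divisors of $p_{v,\lambda}$ and of a unit
gives
\begin{equation}\label{e:eigen}
\tau^*L_\lambda\cong L_\lambda,\qquad
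\tau^*g=\pm g\quad\text{for every unit $g$ on }\bR_{v,w}.
\end{equation}

\begin{lem}\label{l:extend}
Let $v\le w$ in $W^s$. Every sign change $\tau_0$ of $\bZ_{v,w}$ extends to a
sign change of $\bZ_{v,ws}$ that permutes the $s$-panels. If $vs\not\le w$,
there are two such extensions which take $\cR^{>0}_{v,ws}$ to different
components.
\end{lem}

\begin{proof}
The variety $\bZ=\bZ_{v,ws}$ is a $\mathbb P^1$-bundle over its image $\mathbf X$
in the complexification of $G/P_s$, so $\mathbf X$ is normal. It is the
projective bundle of the direct image $\mathcal E$ of $L_\omega$, where $\omega$
is the fundamental weight of $s$. The map $\bZ_{v,w}\to\mathbf X$ is birational.
Hence $\mathbf X$ is $\operatorname{Proj}$ of the section ring of $L_\lambda$ on
$\bZ_{v,w}$, for $\lambda$ with stabilizer $\{1,s\}$. By \eqref{e:eigen},
$\tau_0$ induces an involution $\sigma$ of $\mathbf X$. We identify $\bR_{v,w}$
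and $\bR_{vs,w}$ with their images in $\mathbf X$.

Regard $p=p_{v,\omega}$ and $q=p_{ws,\omega}$ as sections of $\mathcal E$. On a
panel over $\bR_{v,w}\cup\bR_{vs,w}$ they are nonzero linear forms. The zero of
$p$ is the point of the panel in $\bZ_{vs,ws}$, and the zero of $q$ is the point
in $\bZ_{v,w}$. So $p,q$ is a basis of $\mathcal E$ over $\bR_{v,w}$, while over
$\bR_{vs,w}$ we have $q=gp$ for a unit $g$. If $vs\le w$, define $\eta=\pm1$ by
$\tau_0^*g=\eta g$, using \eqref{e:eigen} on $\bZ_{vs,w}$. Otherwise let $\eta$
be either sign.

We claim that the map $\sigma^*\mathcal E\to\mathcal E$ given over $\bR_{v,w}$
by
\[
\sigma^*p\mapsto p,\qquad\sigma^*q\mapsto\eta q
\]
extends to an isomorphism over $\mathbf X$. By normality it suffices to check
this at the generic point of each prime divisor $\Delta$ outside $\bR_{v,w}$.
Such a divisor is the image of some $\bZ_{a,b}\subset\bZ_{v,w}$, so it is stable
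under $\sigma$. Let $f$ be a uniformizer along $\Delta$.

Suppose that $\Delta$ is not the image of
$\bZ_{vs,ws}\cap\bZ_{v,w}=\bZ_{vs,w}$. Then the two rational sections
$\bZ_{vs,ws}$ and $\bZ_{v,w}$ are disjoint over its generic point. So
$\mathcal E$ has a local basis $f^{-i}p,\ f^{-j}q$ for some $i,j$, and the claim
follows because $\sigma^*f/f$ is a unit.

Now let $\Delta$ be the closure of $\bR_{vs,w}$. The charts at $w$ and at $vs$
identify a neighbourhood of $\bR_{vs,w}$ in $\bZ$ with
$\mathbb A^1\times\bR_{vs,w}\times\mathbb A^1$. The two sections become the zero
sets of the two coordinates, so they cross transversally. Hence $p\wedge q$
vanishes to order one along $\Delta$. If $\tilde g$ lifts $g$ to the local ring,
then $p,\ (q-\tilde gp)/f$ is a local basis. The pullback of the second vector
is sent to
\[
\eta\,\frac{q-\tilde gp}{\sigma^*f}
+\frac{\eta\tilde g-\sigma^*\tilde g}{\sigma^*f}\,p .
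\]
The last coefficient is regular by the choice of $\eta$. This proves the claim.

We obtain an automorphism $\tau$ of $\bZ$ that covers $\sigma$ and multiplies
the fibre coordinate $q/p$ by $\eta$. On a dense open set, and hence everywhere,
it is a real involution commuting with $T$. It restricts to $\tau_0$ on
$\bZ_{v,w}$. Every $T$-stable panel in $\bZ$ has two fixed points, at least one
of which lies in $\bZ_{v,w}$, so $\tau$ fixes both. Thus $\tau$ is a sign
change. Finally $q/p$ is a unit on $\bR_{v,ws}$, so opposite values of $\eta$
take $\cR^{>0}_{v,ws}$ to different components.
\end{proof}

Write the Kazhdan--Lusztig $R$-polynomial of $[v,w]$ as
$x^d-d_{v,w}x^{d-1}+\cdots$, where $d=\ell(w)-\ell(v)$.

\begin{prop}\label{p:thin}
The thin components of $\cR_{v,w}$ are the images of $\cR^{>0}_{v,w}$ under sign
changes. There are $2^{d_{v,w}}$ of them.
\end{prop}

\begin{proof}
The images are thin by \eqref{e:thin}. For the converse we use induction on the
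length of the upper element. Let $v\le w$ lie in $W^s$.

By Lemma~\ref{l:shift}, the thin components of $\cR_{vs,ws}$ are the $C_0^s$
with $C_0$ thin in $\cR_{v,w}$. Write $C_0=\tau_0(\cR^{>0}_{v,w})$ and let
$\tau$ be an extension from Lemma~\ref{l:extend}. It commutes with
$z\mapsto z^s$, so $\tau(\cR^{>0}_{vs,ws})=C_0^s$ by (P2).

A thin component of $\cR_{v,ws}$ is one of the products $C_0*\cR^\pm_{w,ws}$,
for a unique thin $C_0$. With $\tau$ as before, $\tau(\cR^{>0}_{v,ws})$ has
$C_0$ in its closure, so it is one of these two products. If $vs\not\le w$, the
two extensions give both products, and they are distinct.

If $vs\le w$, it remains to show that one of the two products is not thin. Write
$C_0=\cR^\delta_{v,vs}*D$ and take $x\in D$. In \eqref{e:bundle} the point
$(x,0)$ lies in the open subset $\cR_{v,ws}$. Let $C'$ be its component. For
$z\in\cR_{v,w}$ close to $x$ we have $(z,0)\in C'$. So $C'$ contains one of the
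two arcs from $z$ to $z^s$ in the panel of $z$, and $z\in\overline{C'}$. Such
points $z$ exist in both $\cR^+_{v,vs}*D$ and $\cR^-_{v,vs}*D$. Hence $C'$ is
one of the two products, and its closure contains both components of
$\cR_{v,vs}$. It is not thin.

The number of thin components is thus the same for $(vs,ws)$ as for $(v,w)$. For
$(v,ws)$ it is the same if $vs\le w$, and twice as large otherwise. The
recursion for the $R$-polynomials \cite{KL} shows that $2^{d_{v,w}}$ obeys the
same rule.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:thin}]
Assume (1). Write $C=\tau(\cR^{>0}_{v,w})$ for a sign change $\tau$, and put
$K=\overline{\cR^{>0}_{v,w}}$. We first note that the fibres of $K\to\pi(K)$ are
connected. Each point of the ball $\pi(K)$ has a decreasing basis of
neighbourhoods $N_j$ whose intersections with the interior are connected. The
fibre over it is the decreasing intersection of the compact connected sets
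$\overline{\pi\inv(N_j)\cap\cR^{>0}_{v,w}}$.

So each such fibre lies in a connected component $\mathbf F$ of a complex fibre
of $\pi$ on $\bZ_{v,w}$. Let $\lambda$ have stabilizer $W_J$. Then $L_\lambda$
is trivial on $\mathbf F$, hence on $\tau(\mathbf F)$ by \eqref{e:eigen}, and so
$\pi(\tau(\mathbf F))$ is a point. It follows that $\pi\circ\tau$ descends to a
continuous surjection $\pi(K)\to\overline{\pi(C)}$. By Theorem~\ref{t:P}, every
cell $\cP^{>0}_{v',w'}$ of $\pi(K)$ is the bijective image of some
$\cR^{>0}_{v'r,w'r}\subseteq K$ with $r$ admissible. It is mapped bijectively
onto the component $\pi(\tau(\cR^{>0}_{v'r,w'r}))$ of $\cP_{v',w'}$. The
surjection is therefore a bijection of compact Hausdorff spaces, which proves
(4).

Clearly (4) implies (2). By the regularity theorem it implies (3), and also (5)
when $J=\emptyset$.

Next assume (2) or (3). Call a stratum of $\cB$ \emph{good} if $\pi$ is
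injective on it. By the remark after Lemma~\ref{l:fibre}, $\pi$ identifies a
good stratum with a stratum of $\cP^J$. Put
$\widetilde\cO_u=\pi\inv(\pi(\cO_u))=\bigcup_{r\in W_J}\cO_{ur}$. Then (2) and
(3) imply, respectively:
\begin{itemize}
\item[(2$'$)] $\overline C$ contains at most one component of each good stratum.
\item[(3$'$)] For every component $D\subseteq\overline C$ of a good stratum and
every $u\in W$, the set $D\cap\widetilde\cO_u$ is connected or empty.
\end{itemize}
To see (3$'$), note that a conjugate of $\gamma$ moves every point of
$\pi(D)\cap\pi(\cO_u)$, within this set, towards $\pi(e_u)$. If the set is
nonempty, then $\pi(e_u)$ lies in the ball $\overline{\pi(D)}$, and so it has
small neighbourhoods that meet the interior $\pi(D)$ in connected sets.

We show by induction on $\ell(w)$ that each of (2$'$) and (3$'$) implies (1). We
may assume $v<w$. Choose $i$ with $w_1=s_iw<w$. Then $w_1\in W^J$.

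Suppose that $v\le w_1$. We claim that the factorization
$C=C_1*\cR^\eps_{w_1,w}$ is unique. Under (2$'$) this holds because
$\cR_{v,w_1}$ and $\cR_{w_1,w}$ are good. Under (3$'$), observe that
$w_1r\not\le w$ for $1\ne r\in W_J$, by length and because $w\in W^J$. Hence
$C\cap\cO_{w_1}=C\cap\widetilde\cO_{w_1}$ is connected, which is the claim. The
component $C_1$ inherits the hypothesis, so it is thin by induction. Then $C$
has only one sign vector on a chain through $w_1$.

Suppose that $v\not\le w_1$. By the lifting property, every $u\in[v,w]$ has
$s_iu<u$, and every $u\in[s_iv,w_1]$ has $s_iu>u$. So $u\mapsto s_iu$ is an
isomorphism between these two intervals. By the last sentence of
Section~\ref{s:charts}, translation by $\dot s_i\inv$ maps $Z_{v,w}$ onto
$Z_{s_iv,w_1}$ and takes $\cR_{a,b}$ onto $\cR_{s_ia,s_ib}$. It commutes with
$\pi$ and permutes the sets $\widetilde\cO_u$. Hence $\dot s_i\inv C$ satisfies
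the hypothesis and is thin by induction. By \eqref{e:thin}, $C$ is thin.

Finally let $J=\emptyset$ and assume (5). On each stratum $\cR_{a,b}$ consider
the unit $\theta_\lambda=p_{b,\lambda}/p_{a,\lambda}$. The function
$p_{u,\lambda}/p_{a,\lambda}$ on $\Omega^a$ is invariant under $U_u^-$, and
$p_{u,\lambda}/p_{b,\lambda}$ on $\Omega_b$ is invariant under $U_u^+$.
Therefore
\[
\theta_\lambda(z)=\theta_\lambda(\phi_u(z))\,\theta_\lambda(\psi_u(z))
\qquad\text{for }z\in\cO_u.
\]
For a cover $u\lessdot u'$ with root $\beta$, the function $\theta_\lambda$ on
$\cR_{u,u'}\cong\R^*$ is a monomial of degree
$\pm\langle u\lambda,\beta^\vee\rangle$. This is odd for some fundamental weight
$\lambda$. So reversing a single sign in a chain always changes the component.

It follows from the charts that $\overline C$ is locally a half-space along each
of its components of codimension one. These components lie in the boundary
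sphere of the ball $\overline C$. By Theorem~\ref{t:B} their closures cover
$\overline C\setminus C$. Since $C$ is a manifold and is open in $\overline C$,
it is the interior of the ball. The argument for (3$'$) now shows that every
$C\cap\cO_u$ with $v\le u\le w$ is connected, so $C$ factors uniquely at each
$u$. On a fixed maximal chain, $C$ thus determines the component of every
initial segment. Two consecutive initial segments determine the sign between
them, by the last paragraph. Hence $C$ is thin.
\end{proof}

\begin{cor}
A component of $\cP_{1,w}$, in particular a component of the open stratum of a
finite-dimensional $G/P$, satisfies the conditions of Theorem~\ref{t:thin} if
and only if it is the totally nonnegative cell for some pinning of $(G,T,B^+)$.
\end{cor}

\begin{proof}
Let $n$ be the number of simple reflections $s_i\le w$. By the recursion in
Proposition~\ref{p:thin}, $\cR_{1,w}$ has $2^n$ thin components. Replacing
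$y_i(t)$ by $y_i(-t)$ for any subset of these $i$ gives $2^n$ pinnings, and each
has a thin totally nonnegative cell. These cells are distinct, since they are
distinguished by which components of the $\cR_{1,s_i}$ lie in their closures.
\end{proof}

\end{document}
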